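\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ee}{\mathrm{e}}

\title{Multigrid methods for linear elasticity with arbitrary geometry and contrast: A nearly linear complexity bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scalar diffusion problems can be solved in nearly linear time regardless of the domain and of jumps in the coefficient. For linear elasticity, the known bounds either depend on the geometry and the material or exceed the number of unknowns by a polynomial factor. We prove that the equations of compressible linear elasticity on a quasi-uniform mesh with $N$ elements, in any fixed dimension, can be solved to relative accuracy $\varepsilon$ in $N(\log N)^{O(1)}\log(1/\varepsilon)$ arithmetic operations, including a randomized setup. The bound is independent of the shape and topology of the domain and of the size and arrangement of the jumps in stiffness. Discontinuous Galerkin discretizations need no condition on the jumps. Conforming discretizations need only a local condition that excludes hinges. The method is a recursion of inexact two-grid schemes with non-Galerkin coarse-grid matrices. Each level multiplies the resistance to relative rotation by four, after which the problem splits locally into scalar Laplacians and can be reduced in size. The framework also covers well-shaped trusses and Kirchhoff plates.
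\end{abstract}

\section{Introduction}

The aim of a multigrid method is to solve a discretized partial differential equation at a cost roughly proportional to the number of unknowns. Algebraic multigrid pursues this aim on complicated domains and with rough coefficients. Its analysis usually starts from a two-grid scheme and treats the remaining levels as an inexact coarse-grid solver. Notay~\cite{Notay} used this view to show that the W-cycle converges uniformly if the two-grid convergence factors stay uniformly below $1/2$. Xu and Zhang~\cite{XZ} obtained two-sided bounds for a general symmetric positive definite (SPD) coarse-grid matrix, and they asked how such a matrix should be constructed. The difficulty is that it must be both accurate and sparse, on every level; see also~\cite{FS}.

For scalar problems, graph sparsification resolves this difficulty. Graph Laplacian systems can be solved in nearly linear time~\cite{ST,KS,JS}, and finite element systems for isotropic diffusion reduce to them~\cite{BHV}. Extending such guarantees to other discretized equations is among the problems collected in~\cite[Section~2.1]{Simons}.

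Linear elasticity is the basic example of a system of equations. Its stiffness matrix is comparable to a Laplacian only up to a weighted Korn constant, which is large for slender structures, porous materials, and stiff inclusions in a soft matrix. Smoothed aggregation~\cite{VMB} works well in many such cases, but has no guarantee for all geometries and coefficients. Spectral coarse spaces~\cite{GenEO} guarantee the convergence rate, but not a nearly linear cost.

The known bounds on the total cost are polynomially larger than the number $N$ of elements. Nested dissection takes $O(N^{3/2})$ operations in two dimensions and $O(N^2)$ in three, with classical matrix multiplication. Daitch and Spielman~\cite{DS} reached $N^{5/4}$, up to logarithms, for well-shaped planar trusses. Kyng, Peng, Schwieterman, and Zhang~\cite{KPSZ} reached $N^{5/3}$ for well-shaped convex tetrahedral trusses and unions of a few of them. Both results assume bounded contrast. In the other direction, Kyng and Zhang~\cite{KZ} proved that unrestricted truss systems are as hard as general linear systems, so some geometric hypothesis is to be expected.

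In this paper, we show that elasticity problems on quasi-uniform meshes can be solved in
\[
N(\log N)^{O(1)}\log(1/\varepsilon)
\]
operations, with constants that depend on neither the domain nor the contrast (Theorem~\ref{thm:elast}). To our knowledge, no bound of the form $N^{1+o(1)}$ was previously available, even for a homogeneous material on a general three-dimensional domain. We assume that the Poisson ratio stays away from the incompressible limit. For conforming elements, we also exclude stiff parts that are joined only at a vertex or along an edge.

The idea is as follows. After a local reduction, each element carries a rigid motion, and each face resists relative translation and relative rotation. Translations and rotations are coupled through lever arms. If the rotational stiffness is multiplied by $4^j$, then lever arms much shorter than $2^j$ mesh widths become negligible. Inside a cube of that size the problem consists of independent scalar Laplacians, so the interior of the cube can be eliminated and the result sparsified. About $N/2^j$ unknowns remain. Consecutive levels differ by a condition number of four, which two Chebyshev steps just compensate for. Since these rates balance exactly, every other approximation has to be made with relative error $O(1/\log N)$.

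Several ingredients are known. Descriptions of elastic energy by rigid motions on a graph appear in~\cite{ShT,DS,KoS}. The cycle is the algebraic multilevel iteration of Axelsson and Vassilevski~\cite{AV}. Recursive sparsification of scalar Schur complements along separators is used in~\cite{GHP}, and randomly shifted cubes are standard in geometric algorithms~\cite{Arora}. The new step is the sequence of stiffened problems, which makes the scalar tools applicable at every scale.

Section~\ref{sec:pre} introduces a network model and recalls the scalar results that we use. Section~\ref{sec:main} constructs the hierarchy and proves the convergence and complexity bounds. Section~\ref{sec:app} applies them to elasticity, and Section~\ref{sec:con} concludes.

\section{Preliminaries}\label{sec:pre}

We count exact arithmetic operations, comparisons, integer parts, and random draws. The dimension $d\ge2$ is fixed. The following notation is used throughout.
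\begin{itemize}
\item[--] $|\cdot|$ is the Euclidean norm of a vector or the Frobenius norm of a matrix.
\item[--] A symmetric matrix is identified with its quadratic form, and $\|x\|_A^2=x^TAx$.
\item[--] $A\preceq B$ means that $B-A$ is positive semidefinite.
\item[--] $A\approx_\eta B$ means $\ee^{-\eta}B\preceq A\preceq \ee^{\eta}B$. This relation is preserved by sums, congruences, and inversion.
\item[--] For a splitting $F\cup C$ of the indices, the Schur complement $\Sc(A,C)$ is the form $x_C\mapsto\min_{x_F}x^TAx$. It is monotone in $A$.
\end{itemize}

\subsection{Networks of affine maps}

Fix $s\ge1$ and a subspace $\mathcal W\subset\R^{s\times d}$, and let
\[
\cQ=\{x\mapsto t+Wx:\ t\in\R^s,\ W\in\mathcal W\}.
\]
For any $c\in\R^d$, the pair $(q(c),\nabla q)$ gives coordinates on $\cQ$. We expand $\nabla q$ in an orthonormal basis of $\mathcal W$. In the main example, $s=d$ and $\mathcal W$ consists of the skew-symmetric matrices, so that $\cQ$ is the space of infinitesimal rigid motions.

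A \emph{network} is a finite multigraph on $V\cup\{o\}$, where $o$ is a ground vertex, with the following data. Each $v\in V$ has a position $y_v\in\R^d$. Each edge $e$ has a position $x_e\in\R^d$ and two weights $w_e,w_e'\ge0$. The energy of $q=(q_v)\in\cQ^V$ is
\begin{equation}\label{eq:net}
\|q\|_A^2=\sum_{e=uv}\Big(w_e\,|q_u(x_e)-q_v(x_e)|^2+w_e'\,|\nabla q_u-\nabla q_v|^2\Big),\qquad q_o=0.
\end{equation}
We assume that $A$ is SPD and that a length $\rho>0$ is given with
\begin{equation}\label{eq:rho}
w_e'\ge\rho^2w_e\qquad\text{for every edge }e.
\end{equation}
The weights are otherwise arbitrary. The \emph{radius} of an edge and the \emph{size} of the network are
\begin{equation}\label{eq:size}
r_e=\rho+\max\{|y_v-x_e|:\ v\in V\text{ is an endpoint of }e\},\qquad
\cN=2+\sum_e\frac{r_e}{\rho}.
\end{equation}
If all radii are $O(\rho)$, then $\cN$ is proportional to the number of edges.

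\subsection{Scalar Laplacians}

A \emph{Laplacian} on a set $U$ is a form $x\mapsto\sum_{e=uv}g_e(x_u-x_v)^2$ on $\R^U$, where the edges join vertices of $U\cup\{o\}$, the weights $g_e$ are nonnegative, and $x_o=0$. If $G$ is such a form and $z=(z_v)$ is a family of vectors or matrices, we write
\[
G[z]=\sum_{e=uv}g_e|z_u-z_v|^2 .
\]
This is the sum of the values of $G$ on the scalar components of $z$.

The next theorem contains all that we need from the theory of Laplacian solvers.

\begin{theorem}[\cite{KS,DKPRS}]\label{thm:scalar}
Let $G$ be a Laplacian with at most $m$ vertices and edges, and let $0<\eta,\delta\le1/2$. There are randomized algorithms that achieve the following with probability at least $1-\delta$.

{\rm(i)} If $G$ is SPD, one can set up a symmetric linear operator $Z$ with $(1-\eta)G^{-1}\preceq Z\preceq G^{-1}$. The setup and each application take $m\log^{O(1)}(m/\delta)\log(1/\eta)$ operations.

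{\rm(ii)} If $F\cup C$ is a splitting with $G_{FF}$ SPD, one can compute a Laplacian $H\approx_\eta\Sc(G,C)$ on $C$ with $O(|C|\eta^{-2}\log(m/\delta))$ edges. This takes $m\eta^{-2}\log^{O(1)}(m/\delta)$ operations.
\end{theorem}

For (i), the approximate Cholesky factorization of Kyng and Sachdeva~\cite{KS} gives a matrix $\widetilde G$ with $\frac12G\preceq\widetilde G\preceq\frac32G$ whose inverse can be applied in nearly linear time. Then $Z$ is the result of $O(\log(1/\eta))$ Richardson steps with $\frac12\widetilde G^{-1}$. Part (ii) is the approximate Schur complement algorithm of Durfee, Kyng, Peebles, Rao, and Sachdeva~\cite{DKPRS}, applied to each connected component with the vertices of $C\cup\{o\}$ retained. Neither operation count depends on the weights.

\section{Convergence and complexity of the multilevel method}\label{sec:main}

In this section, we construct a multilevel preconditioner for the network matrix $A$. After a change of the unit of length, we may assume that $\rho=1$.

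We begin with two lemmas. The first says when a lever arm can be neglected. For two Laplacians $H,H'$ on the same vertex set, a point $x\in\R^d$, and a length $\ell>0$, define
\[
\Phi^{H,H'}_{x,\ell}(q)=H[q(x)]+\ell^2H'[\nabla q],
\]
where $q(x)=(q_v(x))_v$ and $\nabla q=(\nabla q_v)_v$.

\begin{lemma}\label{lem:move}
If $H\preceq2H'$ and $|x-c|\le\eta\ell/2$, then
\begin{equation}\label{eq:move}
\ee^{-\eta}\,\Phi^{H,H'}_{x,\ell}\preceq\Phi^{H,H'}_{c,2\ell}\preceq4\ee^{\eta}\,\Phi^{H,H'}_{x,\ell}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the superscripts. Since $q_v(c)-q_v(x)=\nabla q_v\,(c-x)$, we have
\[
H[q(c)-q(x)]^{1/2}\le|c-x|\,H[\nabla q]^{1/2}\le\frac\eta2\cdot2\ell\,H'[\nabla q]^{1/2}.
\]
By the triangle inequality, each of the seminorms $\Phi_{c,2\ell}^{1/2}$ and $\Phi_{x,2\ell}^{1/2}$ is at most $1+\eta/2$ times the other. Hence $\Phi_{c,2\ell}\approx_\eta\Phi_{x,2\ell}$. It remains to note that $\Phi_{x,\ell}\preceq\Phi_{x,2\ell}\preceq4\Phi_{x,\ell}$.
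\end{proof}

The second lemma approximates the ideal interpolation of a scalar Laplacian at a cost independent of its weights. For a splitting $F\cup C$ with $G_{FF}$ SPD, put
\[
E=\begin{pmatrix}I\\0\end{pmatrix},\qquad
P_*=\begin{pmatrix}-G_{FF}^{-1}G_{FC}\\ I\end{pmatrix}.
\]
Then $E^TGP_*=0$ and $P_*^TGP_*=\Sc(G,C)$.

\begin{lemma}\label{lem:interp}
Let $G$ be a Laplacian with at most $m$ vertices and edges, let $G_{FF}$ be SPD, and let $0<\eta,\delta\le1/2$. With probability at least $1-\delta$, one can set up a symmetric operator $Z\approx_\eta G_{FF}^{-1}$ and an interpolation $P$ whose $C$-block is the identity, such that
\begin{equation}\label{eq:interp}
(P-P_*)^TG(P-P_*)\preceq\eta^2\Sc(G,C).
\end{equation}
The setup and each application of $Z$, $P$, or $P^T$ take $m\log^{O(1)}(m/(\eta\delta))$ operations.
\end{lemma}

\begin{proof}
Discard edges of weight zero and contract $C\cup\{o\}$ to a single root. The resulting multigraph is connected, because $G_{FF}$ is SPD. Take a spanning tree of maximum weight. For $v\in F$, let $\pi(v)\in C\cup\{o\}$ be the vertex at which the tree path from $v$ to the root ends in the uncontracted graph. Put $\pi(v)=v$ on $C\cup\{o\}$, and define a tentative interpolation by $(P_0x)_v=x_{\pi(v)}$.

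Let $e=uv$ be an edge with $\pi(u)\ne\pi(v)$. Then $e$ is not a tree edge, and the paths from $u$ and $v$ to the root share no edge. Together with $e$ they form its fundamental cycle, so all their edges have weight at least $g_e$. In the uncontracted graph, this cycle is a path from $\pi(u)$ to $\pi(v)$ with at most $m$ edges. For every extension $z$ of $x\in\R^C$, the Cauchy--Schwarz inequality therefore gives
\[
g_e\big(x_{\pi(u)}-x_{\pi(v)}\big)^2\le m\,z^TGz.
\]
Summing over $e$ and minimizing over $z$, we obtain $P_0^TGP_0\preceq m^2\Sc(G,C)$.

The matrix $G_{FF}$ is a Laplacian on $F$. Take $Z$ from Theorem~\ref{thm:scalar}(i) with accuracy $\eta/(2m)$, and set
\[
P=P_0-EZE^TGP_0.
\]
Write $P_0=P_*+EY$. Since $E^TGP_*=0$, we have
\[
Y^TG_{FF}Y\preceq P_0^TGP_0\qquad\text{and}\qquad P-P_*=E(I-ZG_{FF})Y.
\]
The $G_{FF}$-norm of $I-ZG_{FF}$ is at most $\eta/(2m)$, and \eqref{eq:interp} follows.
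\end{proof}

We next choose the coarse vertices. Let $J$ be the smallest positive integer with $2^J>128d^2J^2\cN$, so that $J=O(\log\cN)$. Put
\begin{equation}\label{eq:param}
\eta=\frac1{8J},\qquad \ell_j=2^j,\qquad s_j=\frac{\eta\ell_j}{2\sqrt d}\qquad(0\le j\le J).
\end{equation}
Level $0$ is the finest level. Given a shift $a\in[0,s_J)^d$, the \emph{cubes of level $j$} are the sets $a+s_j(k+[0,1)^d)$ with $k\in\mathbb Z^d$. These partitions are nested. We write $c_Q$ for the center of a cube $Q$.

An edge $e$ is \emph{cut} at level $j$ if the closed ball with center $x_e$ and radius $r_e$ is not contained in a single cube of that level. Let $m_j$ be the number of cut edges, and let $V_j\subset V$ be the set of their endpoints other than $o$. An edge that is not cut at level $j$ is not cut at level $j+1$, so $V_{j+1}\subset V_j$. Since $s_0<1\le r_e$, every edge is cut at level $0$, and $V_0=V$. We put $V_j(Q)=\{v\in V_j:y_v\in Q\}$.

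\begin{lemma}\label{lem:count}
If $a$ is uniformly distributed, then with probability at least $1/2$,
\begin{equation}\label{eq:count}
\sum_{j=0}^J2^jm_j\le128d^2J^2\cN.
\end{equation}
In that case $V_J$ is empty.
\end{lemma}

\begin{proof}
In each coordinate direction, the ball of $e$ meets a grid hyperplane of level $j$ with probability at most $2r_e/s_j$. Thus the expectation of $2^jm_j$ is at most $4d^{3/2}\cN/\eta=32d^{3/2}J\cN$. Sum over the $J+1\le2J$ levels and apply Markov's inequality. By the choice of $J$, \eqref{eq:count} forces $m_J<1$.
\end{proof}

We draw shifts until \eqref{eq:count} holds. For an edge $e$, let $H_e$ and $H_e'$ be the Laplacians that consist of this edge alone, with weights $w_e$ and $w_e'$. The matrix of level $j$ acts on $\cQ^{V_j}$ and has the form
\begin{equation}\label{eq:Aj}
A_j=\sum_{e\text{ cut at level }j}\Phi^{H_e,H_e'}_{x_e,\ell_j}
+\sum_{Q\text{ of level }j}\Phi^{H_Q,H_Q'}_{c_Q,\ell_j},
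\end{equation}
where $H_Q$ and $H_Q'$ are Laplacians on $V_j(Q)$. At level $0$ we take $H_Q=H_Q'=0$, so that $A_0=A$. The other levels are produced by the following procedure.

\begin{algo}[Passage from level $j$ to level $j+1$]\label{alg:setup}
For each cube $Q$ of level $j+1$ with $V_j(Q)\ne\emptyset$, do the following.
\begin{enumerate}
\item \emph{Assembly.} Let $G_Q$ be the sum of $H_{Q'}$ over the level-$j$ cubes $Q'\subset Q$, and of $H_e$ over the edges with $x_e\in Q$ that are cut at level $j$ but not at level $j+1$. Form $G_Q'$ in the same way from $H_{Q'}'$ and $H_e'$. Both are Laplacians on $V_j(Q)$.
\item \emph{Splitting.} Put $C=V_{j+1}(Q)$ and $F=V_j(Q)\setminus C$.
\item \emph{Coarse-grid matrix.} Compute $H_Q\approx_\eta\Sc(G_Q,C)$ and $H_Q'\approx_\eta\Sc(G_Q',C)$ by Theorem~\ref{thm:scalar}(ii).
\item \emph{Smoother and interpolation.} Use the coordinates $(q_v(c_Q),\nabla q_v)$ for $v\in V_j(Q)$. On each component of $q(c_Q)$, use the operators $Z$ and $P$ of Lemma~\ref{lem:interp} for $G_Q$. On each component of $\nabla q$, use those for $\ell_{j+1}^2G_Q'$.
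\end{enumerate}
Let $Z_j$ be the direct sum of the operators $EZE^T$ over all cubes and components. Let $P_j:\cQ^{V_{j+1}}\to\cQ^{V_j}$ be the direct sum of the operators $P$.
\end{algo}

The changes of coordinates in Step 4 cost $O(1)$ operations per vertex, and we leave them implicit. The resulting two-grid scheme satisfies the following estimate.

\begin{theorem}\label{thm:TG}
Suppose that all calls to Theorem~\ref{thm:scalar} succeed. Then Algorithm~\ref{alg:setup} is well defined, every $A_j$ is SPD, and for $0\le j<J$,
\begin{equation}\label{eq:TG}
\tfrac14\ee^{-4\eta}A_j^{-1}\preceq Z_j+P_jA_{j+1}^{-1}P_j^T\preceq \ee^{4\eta}A_j^{-1}.
\end{equation}
\end{theorem}

\begin{proof}
We prove by induction that $A_j$ is SPD and that
\begin{equation}\label{eq:inv}
H_Q\preceq \ee^{2j\eta}H_Q'\qquad\text{for all cubes $Q$ of level $j$}.
\end{equation}
Both statements hold for $j=0$. Assume them for some $j<J$. The induction step has three parts and also yields \eqref{eq:TG}.

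\textbf{Step 1: stiffening.} Define a form on $\cQ^{V_j}$ by
\[
\widehat A=\sum_{e\text{ cut at level }j+1}\Phi^{H_e,H_e'}_{x_e,\ell_{j+1}}
+\sum_{Q\text{ of level }j+1}\Phi^{G_Q,G_Q'}_{c_Q,\ell_{j+1}}.
\]
It arises from \eqref{eq:Aj} by replacing each term $\Phi^{H,H'}_{x,\ell_j}$ with $\Phi^{H,H'}_{c,2\ell_j}$. Here either $c=x$, or $c$ is the center of the level-$(j+1)$ cube that contains $x$. Such a cube has diameter $\eta\ell_j$, so $|x-c|\le\eta\ell_j/2$. Every term satisfies $H\preceq2H'$, by \eqref{eq:rho}, \eqref{eq:inv}, and $\ee^{2J\eta}<2$. Lemma~\ref{lem:move} gives
\begin{equation}\label{eq:stiff}
\ee^{-\eta}A_j\preceq\widehat A\preceq4\ee^{\eta}A_j.
\end{equation}
In particular, $\widehat A$ is SPD.

\textbf{Step 2: the coarse-grid matrix.} The edges cut at level $j+1$ involve only the variables in $V_{j+1}$. In the coordinates used in Algorithm~\ref{alg:setup}, the rest of $\widehat A$ is a direct sum of copies of the scalar Laplacians $G_Q$ and $\ell_{j+1}^2G_Q'$. Hence the principal block $\widehat A_F$ belonging to $V_j\setminus V_{j+1}$ is the direct sum of their $FF$-blocks. These blocks are therefore SPD, as the algorithm requires.

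For the same reason, the minimization that defines $S=\Sc(\widehat A,V_{j+1})$ can be done separately for each cube and component. It gives
\[
S=\sum_{e\text{ cut at level }j+1}\Phi^{H_e,H_e'}_{x_e,\ell_{j+1}}
+\sum_{Q\text{ of level }j+1}\Phi^{S_Q,S_Q'}_{c_Q,\ell_{j+1}},
\]
where $S_Q$ and $S_Q'$ are the Schur complements of $G_Q$ and $G_Q'$ on $V_{j+1}(Q)$. Consequently,
\begin{equation}\label{eq:coarse}
A_{j+1}\approx_\eta S,
\end{equation}
and $A_{j+1}$ is SPD. Moreover, $G_Q\preceq \ee^{2j\eta}G_Q'$ implies $S_Q\preceq \ee^{2j\eta}S_Q'$. The two sparsifications then give \eqref{eq:inv} at level $j+1$.

\textbf{Step 3: the two-grid operator.} Now let $E$ and $P_*$ denote the direct sums of the corresponding scalar matrices. Every $q\in\cQ^{V_j}$ has a unique representation $q=Ey+P_jx$. The vector $Ey+(P_j-P_*)x$ vanishes on $V_{j+1}$ and is thus $\widehat A$-orthogonal to $P_*x$. It follows that
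\[
\|q\|_{\widehat A}^2=\|Ey+(P_j-P_*)x\|_{\widehat A}^2+\|x\|_S^2.
\]
Summing \eqref{eq:interp} over cubes and components gives $\|(P_j-P_*)x\|_{\widehat A}\le\eta\|x\|_S$. Therefore
\[
\Big|\,\|q\|_{\widehat A}^2-\|y\|_{\widehat A_F}^2-\|x\|_S^2\Big|
\le2\eta\|y\|_{\widehat A_F}\|x\|_S+\eta^2\|x\|_S^2
\le(\eta+\eta^2)\big(\|y\|_{\widehat A_F}^2+\|x\|_S^2\big).
\]
Since $\eta\le1/8$, the invertible matrix $X=(E\ \ P_j)$ satisfies $X^T\widehat AX\approx_{2\eta}\diag(\widehat A_F,S)$. Inverting this relation, and then using Lemma~\ref{lem:interp} and \eqref{eq:coarse}, we get
\[
\widehat A^{-1}\approx_{2\eta}E\widehat A_F^{-1}E^T+P_jS^{-1}P_j^T
\approx_\eta Z_j+P_jA_{j+1}^{-1}P_j^T.
\]
Together with \eqref{eq:stiff}, this proves \eqref{eq:TG}.
\end{proof}

We now replace $A_{j+1}^{-1}$ by two Chebyshev steps, as in~\cite{AV}. Define
\begin{equation}\label{eq:alpha}
\alpha_J=1,\qquad\alpha_j=\ee^{-1/J}\frac{\alpha_{j+1}}{(1+\alpha_{j+1})^2}\qquad(0\le j<J).
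\end{equation}

\begin{algo}[The cycle $f\mapsto B_jf$]\label{alg:cycle}
If $V_j$ is empty, return the empty vector. Otherwise, put $\alpha=\alpha_{j+1}$ and do the following.
\begin{enumerate}
\item \emph{Restriction:} $g\gets P_j^Tf$.
\item \emph{First coarse-grid solve:} $x\gets B_{j+1}g$.
\item \emph{Second coarse-grid solve:} $x\gets 4(1+\alpha)^{-2}\big((1+\alpha)x-B_{j+1}A_{j+1}x\big)$.
\item \emph{Smoothing and prolongation:} return $\ee^{-4\eta}(Z_jf+P_jx)$.
\end{enumerate}
\end{algo}

The following theorem is our main algebraic result.

\begin{theorem}\label{thm:main}
Let $A$ be the matrix of a network of size $\cN$ that satisfies \eqref{eq:rho}, and let $0<\delta\le1/2$. With probability at least $1-\delta$, the following statements hold.

{\rm(i)} The linear operator $B_0$ is symmetric, and
\begin{equation}\label{eq:main}
\frac{1}{\ee(3J+1)}\,A^{-1}\preceq B_0\preceq A^{-1},\qquad J=O(\log\cN).
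\end{equation}

{\rm(ii)} The setup and each application of $B_0$ take $\cN\log^{O(1)}(\cN/\delta)$ operations.

{\rm(iii)} For every $f$ and every $0<\varepsilon\le1/2$, a vector $q$ with $\|q-A^{-1}f\|_A\le\varepsilon\|A^{-1}f\|_A$ can be computed in $\cN\log^{O(1)}(\cN/\delta)\log(1/\varepsilon)$ operations.

The implied constants depend only on $d$ and $s$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:count}, $O(\log(1/\delta))$ draws produce a shift that satisfies \eqref{eq:count} with probability at least $1-\delta/2$. There are $O(J\cN)$ calls to Theorem~\ref{thm:scalar}, and we divide the remaining failure probability $\delta/2$ among them. Suppose that all these steps succeed.

(i) We show by downward induction that $B_j$ is symmetric and
\begin{equation}\label{eq:ind}
\alpha_jA_j^{-1}\preceq B_j\preceq A_j^{-1}.
\end{equation}
There is nothing to prove for $j=J$. Assume \eqref{eq:ind} for $j+1$, and write $\alpha=\alpha_{j+1}$ and $\beta=4\alpha/(1+\alpha)^2\le1$. Algorithm~\ref{alg:cycle} gives $B_j=\ee^{-4\eta}(Z_j+P_jMP_j^T)$ with the symmetric matrix
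\[
M=\frac{4}{(1+\alpha)^2}\Big((1+\alpha)B_{j+1}-B_{j+1}A_{j+1}B_{j+1}\Big).
\]
We have $MA_{j+1}=p(B_{j+1}A_{j+1})$, where $p(t)=4t(1+\alpha-t)/(1+\alpha)^2$. This polynomial maps $[\alpha,1]$ into $[\beta,1]$. Hence $\beta A_{j+1}^{-1}\preceq M\preceq A_{j+1}^{-1}$. Since $Z_j\succeq0$, Theorem~\ref{thm:TG} yields
\[
\tfrac14\ee^{-8\eta}\beta A_j^{-1}\preceq B_j\preceq A_j^{-1}.
\]
As $8\eta=1/J$, this is \eqref{eq:ind}.

The numbers $\kappa_j=1/\alpha_j\ge1$ satisfy $\kappa_J=1$ and
\[
\kappa_j=\ee^{1/J}\big(\kappa_{j+1}+2+\kappa_{j+1}^{-1}\big)\le \ee^{1/J}(\kappa_{j+1}+3).
\]
Thus $\kappa_0\le \ee(3J+1)$, which proves \eqref{eq:main}.

(ii) We have $|V_j|\le2m_j$. The number of edges in Theorem~\ref{thm:scalar}(ii) is governed by the number of retained vertices, so fill does not accumulate from level to level. All Laplacians in \eqref{eq:Aj} together have $O(m_jJ^2\log(\cN/\delta))$ edges, and so do the $G_Q$ and $G_Q'$ assembled from them. Hence Algorithm~\ref{alg:setup}, and each application of $A_j$, $Z_j$, $P_j$, or $P_j^T$, costs $m_j\log^{O(1)}(\cN/\delta)$ operations. Finding the cut edges and sorting the vertices into cubes costs $O(J\cN\log\cN)$ operations per shift. One application of $B_0$ visits level $j$ at most $2^j$ times. The bound now follows from \eqref{eq:count}.

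(iii) By (i), the conjugate gradient method preconditioned with $B_0$ needs $O(\sqrt J\log(1/\varepsilon))$ iterations.
\end{proof}

\begin{remark}
After scaling, \eqref{eq:TG} bounds the two-grid convergence factor by $3/4+O(1/J)$. This is outside the range in which the W-cycle estimates of~\cite{Notay,XZ} are uniform without further information on the smoother. It is the borderline value for two Chebyshev steps, at which our bound on the condition number grows linearly with the number of levels. A fixed additional loss on each level would cost a power of $\cN$. This is the reason for taking $\eta$ of order $1/J$.
\end{remark}

\begin{remark}\label{rem:pins}
Condition \eqref{eq:rho} excludes ideal pins, and one should not expect to dispense with it. Take any truss in the plane. Introduce a vertex for each joint and each bar, and attach a bar $b=ij$ of stiffness $\gamma$ to its two joints by edges with $w_e=2\gamma$ and $w_e'=0$. If $u_i=q_i(y_i)$ and $\tau$ is the unit direction of the bar, then
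\[
\min_{q_b\text{ rigid}}2\gamma\big(|q_b(y_i)-u_i|^2+|q_b(y_j)-u_j|^2\big)=\gamma\big(\tau\cdot(u_i-u_j)\big)^2.
\]
Thus networks with pins contain all two-dimensional truss problems. By~\cite{KZ}, a nearly linear solver for these would give one for all linear systems with polynomially bounded integer entries and condition number.
\end{remark}

\section{An application to linear elasticity}\label{sec:app}

In this section, we reduce finite element systems for elasticity to networks. The setting is as follows.
\begin{itemize}
\item The body $\Omega\subset\R^d$ is the union of the $N\ge2$ elements of a conforming, shape-regular mesh of simplices or cubes. No other assumption is made on its geometry. Elements $T$ and faces $F$ have diameters $h_T$ and $h_F$.
\item Some boundary faces are clamped, and the others are free. Every face-connected component has a clamped face. (For unsupported bodies, see Remark~\ref{rem:free}.)
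\item Each element has a given modulus $\mu_T>0$. For a constant $\Lambda\ge1$, the elasticity tensor satisfies
\begin{equation}\label{eq:tensor}
\mu_T|\sigma|^2\le\mathbb C(x)\sigma:\sigma\le\Lambda\mu_T|\sigma|^2
\end{equation}
for $x\in T$ and symmetric $\sigma$. The moduli of different elements are unrelated.
\item For a fixed degree $p\ge1$, the space $\widetilde U$ consists of all vector fields whose components lie in $P_p$ (on simplices) or $Q_p$ (on cubes) on each element. The subspace $U$ consists of the continuous fields that vanish on the clamped faces.
\end{itemize}

For an isotropic material, \eqref{eq:tensor} says that the bulk and shear moduli are comparable at each point. In this section, $\lesssim$ and $\simeq$ hide constants that depend only on $d$, $p$, $\Lambda$, and the shape regularity.

For an interior face $F=T\cap T'$, put $\mu_F=\min\{\mu_T,\mu_{T'}\}$ and let $[u]$ be the jump of $u$. For a clamped face $F\subset T$, put $\mu_F=\mu_T$ and $[u]=u|_T$. Sums over $F$ run over these two kinds of faces. Define
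\begin{equation}\label{eq:energy}
\cE(u)=\sum_T\mu_T\|\sym\nabla u\|_{L^2(T)}^2+\sum_F\frac{\mu_F}{h_F}\|[u]\|_{L^2(F)}^2,\qquad u\in\widetilde U.
\end{equation}
We consider two discretizations.

\medskip\noindent
\textbf{(D) Discontinuous elements.} The stiffness matrix $K$ has $O(N)$ nonzero entries and represents a symmetric form on $\widetilde U$ with $\|u\|_K^2\simeq\cE(u)$. The standard example is the symmetric interior penalty method with coefficient-weighted averages and a sufficiently large harmonic-mean penalty; compare~\cite{ESZ}.

\medskip\noindent
\textbf{(C) Conforming elements.} The matrix $K$ represents $\int_\Omega\mathbb C\sym\nabla u:\sym\nabla u$ on $U$, so again $\|u\|_K^2\simeq\cE(u)$. Call a sequence of at most $\Lambda$ elements a \emph{chain} if consecutive elements share a face. In this case we assume that there are no hinges, in the following sense.
\begin{itemize}
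\item[(H)] Any two intersecting elements $T,T'$ are joined by a chain on which the modulus is at least $\min\{\mu_T,\mu_{T'}\}/\Lambda$. Any element $T$ that meets a clamped face is joined to an element having a clamped face by a chain on which the modulus is at least $\mu_T/\Lambda$.
\end{itemize}

Condition (H) is a form of quasi-monotonicity~\cite{DSW}, imposed only at the scale of single elements of the given mesh. For a homogeneous material, it holds whenever the elements around each vertex are face-connected. It allows any number of stiff inclusions, fibers, and sheets, including those that are one element thick, at any contrast.

For $u\in\widetilde U$, let $q_T$ be the $L^2(T)$-projection of $u|_T$ onto the rigid motions, and put $z_T=u|_T-q_T$. We form a network whose vertices are the elements, placed at their barycenters. Each interior face is an edge between its two elements, and each clamped face is an edge to the ground. The edge of $F$ is placed at the barycenter $x_F$ and has weights
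\begin{equation}\label{eq:weights}
w_F=\mu_Fh_F^{d-2},\qquad w_F'=\mu_Fh_F^{d}.
\end{equation}
The network matrix $A$ is SPD, since every vertex is connected to the ground. Condition \eqref{eq:rho} holds with $\rho=\min_Fh_F$, and $r_F\lesssim h_F$. Hence
\begin{equation}\label{eq:Nh}
\cN\lesssim N_h:=\sum_T\frac{h_T}{h_{\min}},\qquad h_{\min}=\min_Th_T.
\end{equation}

The first lemma separates the network from a part that is local to the elements.

\begin{lemma}\label{lem:split}
For $u\in\widetilde U$, one has
\[
\cE(u)\simeq\mathcal D(z)+\|q\|_A^2,\qquad\text{where}\quad
\mathcal D(z)=\sum_T\mu_Th_T^{-2}\|z_T\|_{L^2(T)}^2.
\]
\end{lemma}

\begin{proof}
On a single element, the kernel of $\sym\nabla$ consists of the rigid motions. Scaling and equivalence of norms, which is uniform over shape-regular elements, give
\[
\|\sym\nabla u\|_{L^2(T)}^2\simeq h_T^{-2}\|z_T\|_{L^2(T)}^2,\qquad
h_F^{-1}\|z_T\|_{L^2(F)}^2\lesssim h_T^{-2}\|z_T\|_{L^2(T)}^2\quad(F\subset T).
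\]
So the first sum in \eqref{eq:energy} is equivalent to $\mathcal D(z)$. Since $\mu_F\le\mu_T$ for $F\subset T$, the second sum evaluated at $z$ is $\lesssim\mathcal D(z)$. The triangle inequality now gives
\[
\cE(u)\simeq\mathcal D(z)+\sum_F\frac{\mu_F}{h_F}\|[q]\|_{L^2(F)}^2.
\]

Let $r$ be a rigid motion with gradient $W$. Let $\nu$ be a unit normal of $F$, and put $\Pi=I-\nu\nu^T$. Since $x_F$ is the barycenter,
\[
\|r\|_{L^2(F)}^2=|F|\,|r(x_F)|^2+\int_F|W(x-x_F)|^2
\simeq h_F^{d-1}\big(|r(x_F)|^2+h_F^2|W\Pi|^2\big).
\]
Skew-symmetry gives $\nu^TW\nu=0$, and hence $|W\nu|=|\nu^TW\Pi|\le|W\Pi|$. Therefore $|W\Pi|^2\le|W|^2\le2|W\Pi|^2$. Taking $r=[q]$ and recalling \eqref{eq:weights} completes the proof.
\end{proof}

For conforming elements, we use $\widetilde U$ as a fictitious space in the sense of~\cite{Nep}. For each Lagrange node $\xi$, choose an element $T(\xi)$ of largest modulus that contains it. Define $R:\widetilde U\to U$ by $(Ru)(\xi)=0$ at clamped nodes and $(Ru)(\xi)=u|_{T(\xi)}(\xi)$ at all other nodes. Then $Ru=u$ for $u\in U$.

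\begin{lemma}\label{lem:R}
If {\rm(H)} holds, then $\cE(Ru)\lesssim\cE(u)$ for all $u\in\widetilde U$.
\end{lemma}

\begin{proof}
The field $Ru$ has no jumps, so an inverse inequality gives
\begin{equation}\label{eq:nodal}
\cE(Ru)\lesssim\cE(u)+\sum_T\sum_{\xi\in T}\mu_Th_T^{d-2}\big|u|_T(\xi)-(Ru)(\xi)\big|^2.
\end{equation}
Let $\xi\in T$ be a node that is not clamped. By (H), there is a chain $T=T_0,\dots,T_k=T(\xi)$ on which the modulus is at least $\mu_T/\Lambda$. With $F_i=T_{i-1}\cap T_i$, we have
\[
u|_T(\xi)-(Ru)(\xi)=z_T(\xi)-z_{T_k}(\xi)+\sum_{i=1}^k\big(q_{T_{i-1}}-q_{T_i}\big)(\xi).
\]
All elements of the chain have diameter $\simeq h_T$, and $|\xi-x_{F_i}|\lesssim h_T$. Thus every rigid motion $r$ satisfies
\[
\mu_Th_T^{d-2}|r(\xi)|^2\lesssim w_{F_i}|r(x_{F_i})|^2+w_{F_i}'|\nabla r|^2.
\]
It follows that the term of $(T,\xi)$ in \eqref{eq:nodal} is bounded, up to a constant, by the contributions of $T$ and $T_k$ to $\mathcal D(z)$ and those of $F_1,\dots,F_k$ to $\|q\|_A^2$.

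If $\xi$ is clamped, use a chain that ends at an element $T_k$ with a clamped face. The same identity holds with $q_{T_k}(\xi)$ in place of $-z_{T_k}(\xi)$, and this term is controlled by the edge from $T_k$ to the ground.

An element has at most $2d$ face neighbors and a bounded number of nodes. So each element and each face occurs in a bounded number of these chains. Summation and Lemma~\ref{lem:split} prove the claim.
\end{proof}

Combining the two lemmas with Theorem~\ref{thm:main}, we arrive at the result announced in the introduction.

\begin{theorem}\label{thm:elast}
Let $K$ be the stiffness matrix of {\rm(D)}, or that of {\rm(C)} under condition {\rm(H)}, and let $0<\delta\le1/2$. With probability at least $1-\delta$, one can construct an SPD preconditioner $B$ with
\[
\frac{\lambda_{\max}(BK)}{\lambda_{\min}(BK)}\lesssim\log N_h,
\]
whose setup and application take $N_h\log^{O(1)}(N_h/\delta)$ operations.

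In particular, if the mesh is quasi-uniform, then for every $f$ and every $0<\varepsilon\le1/2$, a vector $u$ with $\|u-K^{-1}f\|_K\le\varepsilon\|K^{-1}f\|_K$ can be computed in
\[
N\log^{O(1)}(N/\delta)\,\log(1/\varepsilon)
\]
operations. The constants depend only on $d$, $p$, $\Lambda$, the shape regularity, and, in the last bound, the ratio $\max_Th_T/h_{\min}$.
\end{theorem}

\begin{proof}
Let $\widetilde K$ be the matrix of $\cE$ on $\widetilde U$. The change of variables $u\mapsto(z,q)$ acts element by element, and $\mathcal D$ is block diagonal with blocks of bounded size. In these variables, define $\widetilde B=\diag(\mathcal D^{-1},B_0)$, where $B_0$ is the network preconditioner. By Lemma~\ref{lem:split}, Theorem~\ref{thm:main}, and \eqref{eq:Nh},
\[
(\log N_h)^{-1}\,g^T\widetilde K^{-1}g\lesssim g^T\widetilde Bg\lesssim g^T\widetilde K^{-1}g\qquad\text{for all }g.
\]
In case (D), take $B=\widetilde B$.

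In case (C), take $B=R\widetilde BR^T$. Since $R$ is the identity on $U$, Lemma~\ref{lem:R} gives
\[
\max_{v\in U\setminus\{0\}}\frac{(f^Tv)^2}{\cE(v)}
\le\max_{u\in\widetilde U\setminus\{0\}}\frac{(f^TRu)^2}{\cE(u)}
\lesssim\max_{v\in U\setminus\{0\}}\frac{(f^Tv)^2}{\cE(v)}.
\]
Thus $f^TR\widetilde K^{-1}R^Tf\simeq f^TK^{-1}f$, and the bound on the condition number follows.

In both cases, all work outside the network preconditioner takes $O(N)$ operations. On a quasi-uniform mesh $N_h=O(N)$, and the last assertion follows by the preconditioned conjugate gradient method.
\end{proof}

\begin{remark}
The bound is also nearly linear for graded meshes in which $O(N/2^i)$ elements have diameter at least $2^ih_{\min}$, for every $i$. Indeed, then $N_h=O(N\log N)$.
\end{remark}

\begin{remark}\label{rem:free}
Suppose that the mesh is face-connected, that no face is clamped, and that $f$ annihilates the rigid motions. Fix an element $T$ with barycenter $y_T$, and add
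\[
\mu_Th_T^{d-2}\big(|q_T(y_T)|^2+h_T^2|\nabla q_T|^2\big)
\]
to both $\|u\|_K^2$ and $\cE(u)$. This adds one ground edge to the network. Lemma~\ref{lem:split} is unchanged. Lemma~\ref{lem:R} also persists, because the new term evaluated at $Ru-u$ is bounded by a constant times the nodal sum in \eqref{eq:nodal}. Testing the modified system with the global rigid motion $q_T$ shows that its solution has $q_T=0$, and hence solves the original system. So Theorem~\ref{thm:elast} applies, with the error measured in the energy seminorm.
\end{remark}

We close with two further classes of problems. The \emph{truss} of a simplicial mesh has a bar on each mesh edge $b=ij$, with unit direction $\tau_b$ and stiffness $\gamma_b>0$. Its energy is $\sum_b\gamma_b(\tau_b\cdot(u_i-u_j))^2$.

\begin{corollary}\label{cor:more}
The conclusions of Theorem~\ref{thm:elast} hold for the following problems.

{\rm(i)} Trusses with $\gamma_b\simeq\sum_{T\supset b}\mu_Th_T^{d-2}$, for given moduli that satisfy {\rm(H)}.

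{\rm(ii)} Discontinuous discretizations of Kirchhoff plates with arbitrary moduli, whose matrices have $O(N)$ nonzero entries and whose energy is equivalent to
\[
\sum_T\mu_T\|\nabla^2u\|_{L^2(T)}^2
+\sum_F\mu_F\Big(h_F^{-3}\|[u]\|_{L^2(F)}^2+h_F^{-1}\|[\nabla u]\|_{L^2(F)}^2\Big).
\]
\end{corollary}

\begin{proof}
(i) Extend the nodal displacements to a piecewise linear field $u$. On a simplex $T$, a bar of length $h_b$ has elongation $h_b\,\tau_b^T(\sym\nabla u)\tau_b$. The values of a quadratic form on the edge directions of a simplex determine that form. By shape regularity,
\[
\sum_{b\subset T}\big(\tau_b\cdot(u_i-u_j)\big)^2\simeq h_T^{2-d}\|\sym\nabla u\|_{L^2(T)}^2.
\]
So the truss energy is equivalent to $\cE$ on $U$ with $p=1$, and the proof of Theorem~\ref{thm:elast} applies.

(ii) Let $\cQ$ be the space of scalar affine functions, and let $q_T$ be the $L^2(T)$-projection of $u$ onto it. Then $\|\nabla^2u\|_{L^2(T)}^2\simeq h_T^{-4}\|z_T\|_{L^2(T)}^2$. For an affine jump $r$, the face term is equivalent to $\mu_Fh_F^{d-4}(|r(x_F)|^2+h_F^2|\nabla r|^2)$. The proof of Lemma~\ref{lem:split} therefore applies with $h_T^{-4}$ in place of $h_T^{-2}$, with $w_F=\mu_Fh_F^{d-4}$, and with $w_F'=h_F^2w_F$. We conclude as in case (D).
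\end{proof}

\begin{remark}
Consider a well-shaped truss whose bar lengths and stiffnesses lie between fixed positive constants. Suppose that it is stiffly connected, meaning that the mesh and the star of each vertex are face-connected. Then (H) holds with constant moduli. Corollary~\ref{cor:more}(i) and Remark~\ref{rem:free} thus reduce the exponent $5/4$ of~\cite{DS} to $1$. They do the same for the exponent $5/3$ that~\cite{KPSZ} obtains for convex tetrahedral trusses, and convexity is no longer needed.
\end{remark}

\section{Conclusions}\label{sec:con}

We have shown that compressible linear elasticity on quasi-uniform meshes can be solved in nearly linear time, uniformly in the geometry and the contrast, provided that the discretization has no hinges. For these problems, this answers the question of~\cite{XZ} on the choice of coarse-grid matrices: one can take sparsified Schur complements of problems with increasing rotational stiffness.

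The result is a complexity bound in exact arithmetic. We have not optimized the power of the logarithm, analyzed rounding errors, or tested the method numerically. The constants deteriorate in the incompressible limit, and strongly graded meshes are covered only through the quantity $N_h$. It remains open whether a uniformly convergent cycle of cost $O(N)$ exists in the same generality.

\end{document}
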